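\documentclass[a4paper,reqno,12pt]{amsart}
\usepackage{amssymb,mathrsfs}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\numberwithin{equation}{section}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ran}{Ran}
\DeclareMathOperator{\tr}{tr}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[A Weyl law for the codimension of the range]
{A Weyl law for the codimension of the range of a pseudo-differential
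operator of principal type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the compatibility conditions needed to solve a non-trapping equation
of principal type up to frequency $\lambda$. In $n$ dimensions their number is
$(\lambda/2\pi)^{n-1}(V+o(1))$, where $V$ is the symplectic volume of the set of
sign changes forbidden by condition $(\Psi)$. The symbol is only assumed to be
smooth and may vanish to infinite order, and the answer does not depend on the
loss of derivatives allowed. We also find a necessary and sufficient condition
for the range of a second operator to be contained in the given range, apart
from $o(\lambda^{n-1})$ dimensions.
\end{abstract}
\maketitle

\section{Introduction}

\noindent
Let $P\in\Psi^m_{\mathrm{cl}}(X)$ be a classical pseudo-differential operator
with principal symbol $p$ on a smooth manifold $X$ of dimension $n\ge2$. We
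assume that $P$ is of principal type, so that on $\Sigma=p^{-1}(0)$ the Hamilton
field $H_p$ is nowhere a complex multiple of the radial field. Lewy \cite{Lewy}
discovered that the equation $Pu=F$ may have no local solution, and it is now
known when this happens. Condition $(\Psi)$ of Nirenberg and Treves \cite{NT}
forbids $\im ap$ to pass from negative to positive values along the oriented
null bicharacteristics of $\re ap$, for any $a\ne0$. It is necessary for local
solvability by the work of Moyer and H\"ormander \cite[Section 26.4]{H}, and
sufficient by the work of Dencker \cite{D}. Lerner showed that under $(\Psi)$
one can solve with a loss of $3/2$ derivatives \cite{L2}, but not always with a
loss of one \cite{L1}.

Much less is known about the range when $(\Psi)$ fails. If $\{\re p,\im p\}$ has
no zero on $\Sigma$, the cokernel is described by a projection of Szeg\H{o} type
\cite{DS,GKS}, whose size is given by the Weyl law of Boutet de Monvel and
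Guillemin \cite{BG}. Lewy conjectured that a non-solvable operator can
essentially be recovered from its range, and H\"ormander \cite[Section 6.2]{H0}
proved this for first order operators with non-zero bracket. Wittsten \cite{W}
allowed $(\Psi)$ to fail in an arbitrary way. He proved that if the range of $Q$
is microlocally contained in that of $P$ near a minimal bicharacteristic, then
the full symbol of $Q-PE$ is flat there for some $E$; see \cite{DW} for systems.
This leaves open how large the cokernel is, where it is located, and what
condition is sufficient for an inclusion.

We answer these three questions to leading order in the frequency. Microlocally,
$p$ is an elliptic multiple of $\tau+if(t,w)$, where $f$ is real and
$w\in T^*\R^{n-1}$. A \emph{well} is a point or segment on which a primitive of
$t\mapsto f(t,w)$ has a local minimum, so the wells are the places where
$(\Psi)$ is violated. Integrating the number of wells with respect to $w$ gives
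a volume, which turns out to be independent of the normal form. Let $V$ be the
volume of the wells in the unit coball bundle, and let $N(\lambda)$ be the number
of linear conditions on $F$ needed to solve $Pu=F$ up to frequency $\lambda$.
Our main result, Theorem \ref{weyl}, is that
\begin{equation}\label{intro}
N(\lambda)=(\lambda/2\pi)^{n-1}(V+o(1))
\end{equation}
under a non-trapping condition. Here one may allow a loss of $1+\kappa$
derivatives for any $\kappa>0$. Since $V=0$ exactly when $(\Psi)$ holds, this is
a quantitative form of the Nirenberg--Treves criterion. Theorem \ref{szego} shows
that the cokernel is equidistributed over the wells.

Theorem \ref{incl} characterizes the operators $Q$ whose range is contained in
that of $P$ apart from $o(\lambda^{n-1})$ dimensions. The condition in \cite{W}
has to be strengthened in two ways. Wells which are not minimal must be taken
into account, and the remainder must vanish to infinite order relative to the
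primitive of $f$, rather than relative to the distance from the well. We do not
characterize inclusions without exceptional dimensions.

When $d\re p$ and $d\im p$ are independent on $\Sigma$, formula \eqref{intro} is
a relative of Demailly's holomorphic Morse inequalities \cite{Dem}, and of the
count of small singular values of $\bar\partial$ in \cite{HSV}. The difficulty
lies in the set where they are dependent. It has no regularity, the bracket
vanishes on it, and it may carry all of $V$. We resolve the approximate cokernel
into coherent states in $w$, a tool brought to solvability theory by Lerner (see
\cite{L2}), and estimate its density, in the spirit of Berman's local Morse
inequalities \cite{B}. For each $w$ this gives an ordinary differential equation,
which we integrate in the direction dictated by the sign of $f$. If the result is
measured in the Hilbert--Schmidt norm, each well contributes at most one unit,
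and the errors only have to be small on average over $w$.

\section{Non-solvable Operators and Their Wells}

\noindent
We take $X$ to be a compact Riemannian manifold, which is no restriction in
local questions. Fix an open set $Y\subset X$, possibly $X$ itself, and assume
that $P$ is of principal type over $\overline Y$. Composing $P$ on the right with
$(1+\Delta)^{(1-m)/2}$, where $\Delta\ge0$ is the Laplacian, we may assume that
$m=1$. We write $d=n-1$ and $h=1/\lambda$, and denote by $E_\lambda$ the spectral
projection of $\sqrt\Delta$ for $[0,\lambda]$. Norms without a subscript are
$L^2$ norms or operator norms. We use the semiclassical calculus as in \cite{Z}.

\begin{dfn}
For $0<\eps<1$, let $N(\lambda,\eps)$ be the smallest codimension of a subspace
of $L^2(Y)$ in which every $F$ can be written
\begin{equation}\label{solve}
F=Pu+F'\ \text{ in }Y,\qquad E_\lambda F'=0,\qquad
\|u\|^2+\|F'\|^2\le\eps^{-2}\|F\|^2 .
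\end{equation}
\end{dfn}

The choice $\eps=\lambda^{-\kappa}$ corresponds to a loss of $1+\kappa$
derivatives. The closure of the form
\[
\q(v)=\|P^*v\|^2+\|(I-E_\lambda)v\|^2,\qquad v\in C_0^\infty(Y),
\]
defines a self-adjoint operator in $L^2(Y)\subset L^2(X)$. Let
$\Pi_{\lambda,\eps}$ be its spectral projection for $[0,\eps^2)$.

\begin{lem}\label{dual}
We have $N(\lambda,\eps)=\rank\Pi_{\lambda,\eps}<\infty$, and \eqref{solve} holds
whenever $\Pi_{\lambda,\eps}F=0$.
\end{lem}
\begin{proof}
The rank is finite since $E_\lambda$ is injective on $\ran\Pi_{\lambda,\eps}$. If
$\Pi_{\lambda,\eps}F=0$ then $|(F,v)|\le\eps^{-1}\|F\|\q(v)^{1/2}$, and the
Hahn--Banach theorem gives \eqref{solve}. A subspace of smaller codimension
contains some $0\ne F\in\ran\Pi_{\lambda,\eps}$, for which \eqref{solve} would
give $\|F\|^2\le\eps^{-1}\|F\|\q(F)^{1/2}<\|F\|^2$.
\end{proof}

Let $\Sigma_0\subset\Sigma$ be the set where $d\re p$ and $d\im p$ are linearly
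dependent. Let $\Sigma_+\subset\Sigma$ be the set where $\{\re p,\im p\}>0$. It is
a symplectic manifold of dimension $2d$, and we denote its Liouville measure by
$\mu_+$. A \emph{one dimensional bicharacteristic} is a curve in $\Sigma$ whose
tangent is a non-zero complex multiple of $H_p$. We assume throughout that
\begin{equation}\label{nontrap}
\parbox{0.8\textwidth}{the one dimensional bicharacteristics over $\overline Y$
have projections of bounded length in $S^*X$.}
\end{equation}
In particular no such projection is a closed curve. The assumption holds if
$\Sigma_0$ is empty, and also if $Y$ is a small neighborhood of a point over
which $\partial_\xi p\ne0$ on $\Sigma$.

A \emph{normal chart} is an open cone in $T^*X\smallsetminus0$ with homogeneous
symplectic coordinates $(t,\tau,w)$, $w=(x,\xi)\in\R^{2d}$, $\xi\ne0$, in which
\[
ap=\tau+if(t,w)
\]
with $f$ real and $a\ne0$ homogeneous. Every characteristic point lies in a
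normal chart, and so does every compact one dimensional bicharacteristic with
injective projection in $S^*X$. Every point of $\Sigma_+$ lies in a normal chart
with $f=t\xi_d$ and $\xi_d>0$, which we call a \emph{Mizohata chart}. These facts
are 21.3.6, 26.4.13 and 21.3.3 in \cite{H}.

In a normal chart we identify $\{\tau=0\}$ with an open set in $(t,w)$ space, and
use the same letter for an open set and its intersection with $\{\tau=0\}$. Then
$\Sigma_0=\{f=0,\ df=0\}$, and the one dimensional bicharacteristics are the
segments in $\Sigma_0$ parallel to the $t$ axis.

\begin{dfn}
A \emph{well} in a normal chart is a segment $\gamma=[t_0,t_1]\times\{w\}$,
$t_0\le t_1$, such that
\[
\Phi(t)=\int_{t_0}^tf(t',w)\,dt'
\]
is non-negative near $[t_0,t_1]$ and vanishes on $[t_0,t_1]$, but on no larger
interval. The well is \emph{simple} if it is a point of $\Sigma_+$, and
\emph{degenerate} otherwise. We denote by $J_\gamma(s)$ the component of
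$\{\Phi\le s\}$ containing $[t_0,t_1]$.
\end{dfn}

For small $s>0$, $J_\gamma(s)$ is a compact interval, which shrinks to
$[t_0,t_1]$ as $s\to0$. On a degenerate well $f=\partial_tf=0$. There are points
with $f<0$ arbitrarily close to the left of a well, and points with $f>0$
arbitrarily close to the right. Conversely, minimizing a primitive shows that
every segment on which $f$ goes from a negative to a positive value contains a
well. Hence the number $n_O(w)$ of wells on the line $w$ which are contained in
an open set $O$ is the largest number of disjoint such segments in $O$. It is a
lower semicontinuous function of $w$.

\begin{dfn}
If $O$ is open and relatively compact in a normal chart, we set
\[
\vol(O)=\int n_O(w)\,dw\in[0,\infty].
\]
For open $\Omega\subset T^*X\smallsetminus0$ we let $\Vol(\Omega)$ be the
supremum of $\sum\vol(O_j)$ over all finite disjoint families of such sets
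$O_j\Subset\Omega$. Finally, $V(Y)=\Vol(\Omega_Y)$, where $\Omega_Y$ is the set
of non-zero covectors over $Y$ of length less than $1$.
\end{dfn}

The simple wells contribute $\mu_+(O)$ to $\vol(O)$. By Sard's theorem,
$\vol(O)=\mu_+(O)$ if $O\cap\Sigma_0=\emptyset$. Dilating the fibers by a factor
$\rho$ multiplies $\Vol$ by $\rho^d$. Moreover, $V(Y)>0$ if and only if $(\Psi)$
fails over $Y$. Indeed, $n_O$ is lower semicontinuous, and a failure of $(\Psi)$
can always be seen in a normal chart \cite[Section 26.4]{H}.

\begin{thm}\label{weyl}
Assume that $\eps=\eps(\lambda)\to0$ and that $\eps\ge\lambda^{-\kappa}$ for some
$\kappa$. Then
\[
V(Y)\le\liminf_{\lambda\to\infty}\frac{N(\lambda,\eps)}{(\lambda/2\pi)^{n-1}}
\le\limsup_{\lambda\to\infty}\frac{N(\lambda,\eps)}{(\lambda/2\pi)^{n-1}}
\le\inf_{Y'\supset\overline Y}V(Y'),
\]
where $Y'$ is open. Furthermore, $\Vol(O)=\vol(O)$ for every open set $O$ which
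is relatively compact in a normal chart.
\end{thm}

We call $Y$ \emph{regular} if the two extreme members agree, so that
\eqref{intro} holds, possibly with $V=\infty$. The set $Y=X$ is regular. By
monotonicity, so are all but countably many members of a family of concentric
balls.

To state the other results we need the normal form of the operator. Fix an open
set $O_0$ which is relatively compact in a normal chart, and write $\Op$ for the
semiclassical Weyl quantization in $x$, with $t$ as a parameter. We conjugate by
a Fourier integral operator and remove $\tau$ from the lower order terms by the
Malgrange preparation theorem, as in \cite[Section 2]{W}. This gives
\[
L=\partial_t+h^{-1}\Op(f)+\Op(b)+h\Op(b_1)
\]
and bounded semiclassical Fourier integral operators $U,B:L^2(X)\to L^2(\R^n)$,
with compact microsupport in the chart, such that
\begin{equation}\label{model}
\Op(\theta)(LU-BP^*)=\cO(h^\infty),\qquad\theta=\theta(t,w)\in C_0^\infty(O_0).
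\end{equation}
Here $\|U\|\le1+\cO(h)$. Near $\overline{O_0}\cap\{\tau=0\}$, $U$ is microlocally
unitary and $B$ is elliptic. No cutoff in $\tau$ is needed in \eqref{model},
because $P$ is elliptic for $\tau\ne0$ and the error there can be put into $B$.
The symbols have been cut off outside $O_0$, so that $f$, $b$ and $b_1$ are
bounded in $C_0^\infty(\R^{1+2d})$, and only $b_1$ depends on $h$. The remainder
in \eqref{model} is $\cO(h^\infty)$ also in the Hilbert--Schmidt norm.

If $Q\in\Psi^0_{\mathrm{cl}}(X)$, the same division gives a bounded $B_1$ with
\begin{equation}\label{rem}
\Op(\theta)(UQ^*-B_1P^*-\Op(r)U)=\cO(h^\infty),\qquad
r\sim\sum_{j\ge0}h^jr_j(t,w).
\end{equation}
Thus $\Op(r)$ is the adjoint of the remainder $Q-PE$ studied in \cite{W}.

For a well $\gamma\subset O_0$, let $m_\gamma$ be the probability measure on
$\gamma$ with density proportional to $\exp(-2\int^t\re b)$, or the Dirac measure
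if $\gamma$ is a point. For $O\Subset O_0$ with $\vol(O)<\infty$ we set
\[
\mu_O=\int\sum_\gamma m_\gamma\,dw,
\]
where the sum is over the wells in $O$ on the line $w$. The integrand is
measurable, since each of these finitely many wells is the set of minima of a
primitive on an interval with rational end points. The mass of $\mu_O$ is
$\vol(O)$.

\begin{thm}\label{szego}
Let $Y$ be regular with $V(Y)<\infty$, and let $\mu_P$ be the smallest measure
which majorizes $\mu_O$ for all $O\Subset\Omega_Y$. If $\eps$ is as in Theorem
\ref{weyl} and $A\in\Psi^0_{\mathrm{cl}}(X)$ has principal symbol $a$, then
\[
(2\pi/\lambda)^{n-1}\tr(\Pi_{\lambda,\eps}A)\to\int a\,d\mu_P .
\]
\end{thm}

\begin{dfn}\label{almost}
The range of $Q\in\Psi^0_{\mathrm{cl}}(X)$ is \emph{almost contained} in the
range of $P$ over $Y$ if for every $M$ there are subspaces of $L^2(X)$ of
codimension $o(\lambda^{n-1})$ in which every $F$ satisfies
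\begin{gather*}
QF=Pu+F'+F''\ \text{ in }Y,\qquad E_\lambda F'=0,\\
\|u\|+\|F'\|\le\lambda\|F\|,\qquad\|F''\|\le\lambda^{-M}\|F\|.
\end{gather*}
\end{dfn}

As with $P$, the choice of order is only a normalization. The wells in $O$ carry
the measure obtained by counting on each line and integrating in $w$. The phrases
``almost every well'' and ``in measure'' refer to this measure.

\begin{thm}\label{incl}
Let $Y$ be regular with $V(Y)<\infty$. The range of $Q$ is almost contained in
the range of $P$ over $Y$ if and only if, for every $O\Subset\Omega_Y$ relatively
compact in a normal chart and all $j$ and $M$,
\begin{equation}\label{crit}
s^{-M}\max_{t\in J_\gamma(s)}|r_j(t,w)|\to0\quad\text{as }s\to0
\end{equation}
in measure on the set of wells $\gamma\subset O$. For the sufficiency it is
enough to have \eqref{crit} on disjoint families whose volumes approach $V(Y)$.
\end{thm}

If $f$ has a zero of finite order in $t$ at $\gamma$, then \eqref{crit} for all
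$M$ just means that $r_j(\cdot,w)$ is flat there.

Theorem \ref{incl} is proved in Section \ref{sec:incl}. We now reduce Theorems
\ref{weyl} and \ref{szego} to local statements. A sequence of orthogonal
projections $\Pi=\Pi_h$ in $L^2(X)$, $h\to0$, is called \emph{admissible} if
$\|P^*\Pi\|\to0$, $\rank\Pi=\cO(h^{-d})$, and there is a measure $\mu$ such that
\[
(2\pi h)^d\tr(\Pi A)\to\int a\,d\mu
\]
for every semiclassical pseudo-differential operator $A$ with compact
microsupport in $T^*X\smallsetminus0$ and principal symbol $a$. Given the first
two conditions, the third holds for a subsequence. The measure $\mu$ is positive,
finite and carried by $\Sigma$.

\begin{thm}\label{upper}
Let $\Pi$ be admissible, with $\mu$ supported in a closed set $K$. Then the
following holds in every normal chart.
\begin{enumerate}
\item[(i)] $\mu\le\mu_+$ in the complement of $\Sigma_0$.
\item[(ii)] Let $S\subset K\cap\Sigma_0$ be compact, and assume that $S$ contains
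every $t$ segment in $K\cap\Sigma_0$ which meets it. Then $\mu(S)\le\vol(O)$ for
every open $O\supset S$.
\end{enumerate}
\end{thm}

\begin{lem}\label{apriori}
Let $A$ be a semiclassical pseudo-differential operator with compact microsupport
in $T^*X\smallsetminus0$. Assume that the characteristic points of the
microsupport are covered by sets $O_i$ with $\vol(O_i)<\infty$. Then there is a
function $\vartheta_1\in C_0^\infty(0,\infty)$ such that, for every $\eta>0$, all
sufficiently small $h$ and all orthogonal projections $\Pi$ of finite rank,
\[
\|A\Pi\|_\HS^2\le C_\eta h^{-d}+\eta\|\vartheta_1(h^2\Delta)\Pi\|_\HS^2
+C_\eta\|\vartheta_1(h^2\Delta)P^*\Pi\|_\HS^2 .
\]
\end{lem}

\begin{thm}\label{lower}
Let $\Pi$ be admissible and let $\Omega$ be open. Assume that $(I-\Pi)v\to0$ for
every bounded family $v$ which is microlocalized in a compact subset of $\Omega$
and satisfies $P^*v=\cO(h^\infty)$. Then $\vol(O)<\infty$ and $\mu\ge\mu_O$ for
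every $O\Subset\Omega$ which is relatively compact in a normal chart.
\end{thm}

These are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

\begin{proof}[Proof of Theorems \ref{weyl} and \ref{szego}]
Write $\Pi=\Pi_{\lambda,\eps}$ and $N=\rank\Pi$.

i) \emph{The lower bound.} It suffices to consider an admissible sequence. If $v$
is as in Theorem \ref{lower} with $\Omega=\Omega_Y$, then $v$ differs by
$\cO(h^\infty)$ from a function in $C_0^\infty(Y)$ on which $\q$ is
$\cO(h^\infty)$. Since $\eps\ge h^\kappa$, we get $(I-\Pi)v\to0$. Hence
$\mu\ge\mu_O$ for all $O\Subset\Omega_Y$, and
$\liminf(2\pi h)^dN\ge\mu(\Omega_Y)\ge V(Y)$.

ii) \emph{No mass is lost.} Assume that $V(Y')<\infty$, where
$Y'\supset\overline Y$ is so small that $P$ is of principal type over $Y'$. Take
$\zeta\in C_0^\infty(Y')$ equal to $1$ on $Y$, and
$\vartheta\in C_0^\infty(0,\infty)$ with $\sum_{k\in\mathbb Z}\vartheta(4^{-k}\cdot)^2=1$.
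By the homogeneity of $\Vol$, Lemma \ref{apriori} applies to
$A=\vartheta(h^2\Delta)\zeta$. We use it with the parameters $2^{-k}$ in place of
$h$ and sum over $2^k\le C\delta\lambda$. The finitely many terms which it does
not cover are bounded. Since $\|P^*\Pi\|_\HS^2\le\eps^2N$, we obtain
\begin{equation}\label{tight}
\|E_{\delta\lambda}\Pi\|_\HS^2\le C_\eta(1+\delta\lambda)^d+(C\eta+C_\eta\eps^2)N,
\qquad0<\delta\le1 .
\end{equation}
Also $\|(I-E_\lambda)\Pi\|^2_\HS\le\eps^2N$. Taking $\delta=1$ and $\eta$ small
gives $N=\cO(\lambda^d)$, so every sequence has an admissible subsequence. Its
measure $\mu$ is supported in the set $K$ of non-zero covectors over
$\overline Y$ of length at most $1$. Taking first $\eta$ and then $\delta$ small
in \eqref{tight}, we see that low frequencies are negligible. Thus
\begin{equation}\label{trace}
(2\pi h)^d\tr(\Pi A)\to\int a\,d\mu,\qquad A\in\Psi^0_{\mathrm{cl}}(X).
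\end{equation}
In particular $(2\pi h)^dN\to\mu(K)$.

iii) \emph{The upper bound.} By \eqref{nontrap}, $K_0=K\cap\Sigma_0$ is a
disjoint union of compact arcs. Each is a point or a maximal one dimensional
bicharacteristic in $K$, and each lies in a normal chart. By maximality an arc
has a neighborhood $\mathcal B=I\times W\times\{|\tau|<\delta\}$ whose ends
$\partial I\times\overline W$ do not meet $K_0$. Every arc which meets
$\mathcal B$ is contained in it. Cover $K_0$ by a sequence of such boxes. The sets
\[
(K_0\cap\mathcal B_j)\smallsetminus\bigcup_{i<j}\mathcal B_i
\]
are disjoint unions of arcs, and they become compact if $w$ is restricted to a
compact subset of $W_j$. Hence finitely many disjoint sets $S_j$ as in Theorem
\ref{upper}(ii) carry all of $\mu(K_0)$ except an arbitrarily small amount.

By Theorem \ref{upper}(i), $\mu(K\smallsetminus\Sigma_0)$ is likewise almost
exhausted by finitely many disjoint compact subsets of $K\cap\Sigma_+$, each in a
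chart, on which $\mu\le\mu_+$. For any $\rho>1$, all these compact sets have
disjoint neighborhoods which are relatively compact in the dilate
$\rho\,\Omega_{Y'}$. Therefore $\mu(K)\le\rho^dV(Y')$, and we let $\rho\to1$.

iv) \emph{Theorem \ref{szego}.} Every limit measure satisfies $\mu\ge\mu_P$ by
i). Its mass is $V(Y)$, and the mass of $\mu_P$ is at least $V(Y)$. Hence
$\mu=\mu_P$, and \eqref{trace} gives the theorem.

v) \emph{Independence of the chart.} Exhausting $O$ from inside gives
$\Vol(O)\ge\vol(O)$. For the converse, assume that $\vol(O)<\infty$, and let
$O_j\Subset O$ be a finite disjoint family in arbitrary charts. Choose $A$ with
compact microsupport $K\subset O$, microlocally equal to $I$ near
$\bigcup\overline{O_j}$. Let $\Pi$ be the spectral projection for $[0,h^2)$ of the
form $\|P^*v\|^2+\|(I-A)v\|^2$ in $L^2(X)$. Its rank is finite since $A$ is
compact, and it is $\cO(h^{-d})$ by Lemma \ref{apriori}. For a limit measure,
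Theorem \ref{lower} gives $\sum\vol(O_j)\le\mu(K)$. The argument in iii), carried
out in the chart of $O$ with $S=K\cap\Sigma_0$, gives $\mu(K)\le\vol(O)$.
\end{proof}

\begin{ex}
Let $P$ be a complex vector field on a compact three dimensional manifold, with
linearly independent real and imaginary parts. Let $\omega$ be a real one-form of
unit length which annihilates them. Then $\Sigma_0=\emptyset$ and
$\Sigma=\{s\omega:s\neq0\}$, so
\[
N(\lambda,\eps)=\frac{\lambda^2}{8\pi^2}\int_X|\omega\wedge d\omega|+o(\lambda^2),
\]
however the Levi form vanishes or changes sign. On the standard sphere $S^3$ the
main term is $\lambda^2/2$, in agreement with the number of holomorphic monomials
in two variables of degree at most $\lambda$.
\end{ex}

\begin{ex}
Let $P=D_t+ig(t,x)D_x$ near the closure of $Y=(-2,2)\times(0,1)$, regarded as a
subset of a flat torus, and let $Q$ be multiplication by $q(t)$. In both of the
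following cases each line with $\xi>0$ has one well, so $N\sim\lambda/2\pi$.

First let $g=g(t)$, with $tg(t)>0$ for $t\ne0$. Then \eqref{crit} means that
$|q(t)|\le C_M(\int_0^tg)^M$ near $0$ for every $M$. If $|g|=e^{-1/t^2}$, this
holds for $q=e^{-1/t^4}$, but not for the flat function $q=e^{-1/|t|}$.

Next let $g=g_0(t)+tg_1(x)$, where $g_0=0$ on $[-1,1]$ and $tg_0>0$ elsewhere. Let
$g_1\ge0$ vanish exactly on a nowhere dense set $Z\subset(0,1)$ of positive
measure. The minimal bicharacteristics of \cite{W} are the points with $t=0$. For
$x\in Z$, however, the well is all of $[-1,1]$. By Theorem \ref{szego} a fraction
$|Z|$ of the cokernel is spread over these segments, and by Theorem \ref{incl} an
inclusion forces $q$ to vanish on $[-1,1]$.
\end{ex}

\section{Proof of Theorem \ref{upper}}\label{sec:upper}

\noindent
We work with the model \eqref{model}. The symbol $\nabla$ denotes the gradient in
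$w$, and $f_j$, $f_{jl}$ are derivatives in $w$. For $\psi\in\cS(\R^d)$ and
$w=(y,\xi)$ put
\[
\psi_w(x)=h^{-d/4}e^{i\langle x-y,\xi\rangle/h}\psi((x-y)/\sqrt h).
\]
Then
\begin{equation}\label{moyal}
\int|(u,\psi_w)|^2dw=(2\pi h)^d\|\psi\|^2\|u\|^2 .
\end{equation}
Define $T_w^\psi:L^2(\R^n)\to L^2(\R)$ by $T^\psi_wu(t)=(u(t),\psi_w)$. For an
orthogonal projection $\Pi$ of finite rank, set
\[
\Gamma_w^\psi=T_w^\psi U\Pi,\qquad\text{so that}\quad
\|\Gamma^\psi_w\|\le(1+\cO(h))\|\psi\| .
\]
Let $\chi\in C_0^\infty(O_0)$ be real. The operator
$(2\pi h)^{-d}\int(T_w^\psi)^*\chi^2T_w^\psi\,dw$ has as Weyl symbol the
convolution of $\chi^2$ with a Wigner function of width $\sqrt h$ and integral
$\|\psi\|^2$. Hence
\begin{multline}\label{density}
\int\|\chi\Gamma_w^\psi\|_\HS^2dw\\
=(2\pi h)^d\big(\|\psi\|^2\|\Op(\chi)U\Pi\|_\HS^2+\cO(h^{1/2})\|U\Pi\|_\HS^2\big).
\end{multline}
For admissible $\Pi$ this tends to $\|\psi\|^2\int\chi^2d\mu$, because $\mu$ is
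carried by $\tau=0$.

Let $(Z_1,\dots,Z_{2d})=(x,D_x)$. Taylor expansion of the symbols at $w$ gives
\begin{equation}\label{conj}
L(\psi(t)_w)=\big((\partial_t+f(t,w)/h+b(t,w)+\mathcal W(t))\psi(t)\big)_w,
\end{equation}
where
\begin{equation}\label{W}
\mathcal W=h^{-1/2}\sum f_jZ_j+\tfrac12\sum f_{jl}Z_jZ_l+h^{1/2}\mathcal W_0 .
\end{equation}
The operators $\mathcal W_0$ and their adjoints are equicontinuous on $\cS$ as
$t,w,h$ vary, since all derivatives of their symbols are
$\cO(\langle Z\rangle^3)$.

Let $\varphi$ be the normalized Gaussian. We write $T_w$ and $\Gamma$ when
$\psi=\varphi$, $\Gamma^j$ when $\psi=Z_j\varphi$, and $\Gamma^{jl}$ when
$\psi=Z_jZ_l\varphi/2$. By \eqref{conj} and \eqref{W},
\begin{equation}\label{ode}
(\partial_t+f/h+b)\Gamma=-h^{-1/2}\sum f_j\Gamma^j-\sum f_{jl}\Gamma^{jl}+\mathcal R_w,
\end{equation}
where
\begin{equation}\label{R}
\int\|\chi\mathcal R_w\|_\HS^2dw\le
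Ch^d\big(\|BP^*\Pi\|_\HS^2+h\|U\Pi\|_\HS^2\big)+\cO(h^\infty).
\end{equation}
Indeed, the part $T_wLU\Pi$ of $\mathcal R_w$ is estimated by \eqref{model} and
\eqref{moyal}. In the remaining part we expand $\mathcal W_0^*\varphi$ in Hermite
functions, with uniformly rapidly decreasing coefficients, and apply
\eqref{moyal} to each term.

Let $I$ be a bounded interval containing the projection of $O_0$ on the $t$ axis.
On the hypersurface $\{f=0,\ df\ne0\}$ we have the Leray measure
$\delta(f)=dS/|df|$, and we put
\[
\nu=|\nabla f|^2\delta(f).
\]
This measure is finite by Lemma \ref{layer}, and $\nu(\Sigma_0)=0$.

\begin{prop}\label{main}
Let $O\subset O_0$ be open with $\vol(O)<\infty$. Let $\chi\in C_0^\infty(O)$
satisfy $0\le\chi\le1$, and write $\partial_t\chi=m_1+m_2$ with real
$m_i\in C_0^\infty(O)$. For fixed $\Lambda\ge1$ we have, as $h\to0$,
\begin{align*}
\int\|\chi\Gamma\|^2_\HS dw\le{}&\vol(O)
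+\frac{C_0}{\Lambda^2}\sum_j\int\|\chi\Gamma^j\|_\HS^2dw+C_0\Lambda^2\nu(O)\\
&+C_0\iint_{f=0}m_1^2\,dt\,dw+C_0\int\|m_2\Gamma\|_\HS^2dw\\
&+Ch^d\big(\|BP^*\Pi\|_\HS^2+h\|U\Pi\|_\HS^2\big)+o(1).
\end{align*}
The term $o(1)$ is uniform in $\Pi$, and $C_0$ depends only on $d$, $|I|$ and
$\sup|b|$.
\end{prop}

\begin{proof}
Fix $w$ with $n_O(w)<\infty$. Define functions of $t$ by
\[
c=h^{-1/2}|\nabla f|,\qquad\beta=\Lambda c\,\mathbf 1_{\{|f|/h<\Lambda c\}},
\qquad\alpha=|f|/h+\beta .
\]
Then $\alpha\ge\Lambda c$. Let $k$ denote both the kernel
\[
k(t,s)=\exp\Big(-\Big|\int_s^t\alpha\Big|\Big),\qquad s,t\in I,
\]
and the corresponding integral operator.

i) \emph{Integration of the equation.} The support of $\chi(\cdot,w)$ lies in the
interior of finitely many disjoint compact intervals contained in $O$. Divide
them into as few subintervals as possible on each of which $\sigma f\ge0$ for a
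constant $\sigma=\pm1$. There are at most $n_O(w)$ division points $t_i$ where
$\sigma$ passes from $-1$ to $1$.

Let $y$ be smooth with support in these intervals, and set
$z=y'+(\sigma\alpha+b)y$. We solve for $y$ from the left end point of each
subinterval with $\sigma=1$, and from the right end point of each subinterval
with $\sigma=-1$. Each starting point is a $t_i$ or a zero of $y$. Thus
\[
y=\sum_iy(t_i)e_i+Gz,\qquad|G(t,s)|\le C_0k(t,s),
\]
where the functions $e_i$ and the integral operator $G$ do not depend on $y$. Let
$\pi$ be the orthogonal projection on the span of the $e_i$, and put
$\mathcal Z=(\partial_t+\sigma\alpha+b)\chi\Gamma$. Since
$(I-\pi)\chi\Gamma=(I-\pi)G\mathcal Z$, we obtain
\begin{equation}\label{key}
\begin{aligned}
\|\chi\Gamma\|_\HS^2&=\|\pi\chi\Gamma\|_\HS^2+\|(I-\pi)\chi\Gamma\|_\HS^2\\
&\le(1+\cO(h))\,n_O(w)+\|G\mathcal Z\|_\HS^2 .
\end{aligned}
\end{equation}
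By \eqref{ode},
\begin{equation}\label{Z}
\mathcal Z=\sigma\beta\chi\Gamma-h^{-1/2}\sum f_j\chi\Gamma^j
-\sum f_{jl}\chi\Gamma^{jl}+(m_1+m_2)\Gamma+\chi\mathcal R_w .
\end{equation}
We estimate each term of $G\mathcal Z$ by taking the Hilbert--Schmidt norm of one
factor and the operator norm of the other. Integrals in $w$ are over a fixed
bounded set.

ii) \emph{The last three terms.} If $f(s,w)\ne0$ and $t\ne s$ then $k(t,s)\to0$
as $h\to0$. By dominated convergence, every bounded function $m$ satisfies
\[
\limsup_{h\to0}\int\|km\|_\HS^2dw\le|I|\iint_{f=0}|m|^2dt\,dw .
\]
The operators $\Gamma$ and $\Gamma^{jl}$ are bounded, so this takes care of
$m_1\Gamma$. It also shows that the terms with $f_{jl}$ contribute $o(1)$, since
$f_{jl}=0$ almost everywhere on $\{f=0\}$. For $m_2\Gamma$ and
$\chi\mathcal R_w$ we use $\|G\|\le C_0$ and \eqref{R}.

iii) \emph{The first two terms for small gradients.} Let $\mathbf 1_<$ be the
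characteristic function of $\{|\nabla f|<h^{2/5}\}$, and put
$\mathbf 1_>=1-\mathbf 1_<$. We have
\[
c^2\mathbf 1_<\le h^{1/10}\alpha\ \text{ if }|f|\ge h^{7/10},\qquad
c^2\mathbf 1_<\le h^{-3/5}|\nabla f|\ \text{ everywhere}.
\]
Moreover $\int k(t,s)^2\alpha(s)\,ds\le1$. Using Lemma \ref{small} with exponent
$9/10$ on the set where $|f|<h^{7/10}$, we get
\[
\int\|kc\mathbf 1_<\|_\HS^2dw\le Ch^{1/10}+Ch^{-3/5+63/100}\to0 .
\]
Since $\beta\le\Lambda c$, the first two terms of \eqref{Z} contribute $o(1)$
after multiplication by $\mathbf 1_<$.

iv) \emph{The first two terms for large gradients.} Suppose that
$|\nabla f(s,w)|\ge h^{2/5}$. For $|t-s|\le h^{9/100}$, $\nabla f(t,w)$ differs
from its Taylor polynomial of degree four at $s$ by
$\cO(h^{9/20})=o(|\nabla f(s,w)|)$. For polynomials of degree four, the mean of
the modulus over an interval is at least a fixed multiple of the modulus at an
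end point. Hence, with an absolute constant $c_1>0$ and for small $h$,
\[
\Big|\int_s^t\alpha\Big|\ge c_1\Lambda c(s)\min(|t-s|,h^{9/100}).
\]
Since $h^{-1/10}\le c(s)\le Ch^{-1/2}$, it follows that
\begin{equation}\label{col}
\int k(t,s)\,dt\le\frac{C_0}{\Lambda c(s)} .
\end{equation}
We also have $\int k(t,s)c(s)\,ds\le2/\Lambda$, because $\Lambda c\le\alpha$.
Schur's test gives $\|kc\mathbf 1_>\|\le C_0/\Lambda$, which produces the term
with $\Gamma^j$ in the proposition.

Finally, \eqref{col} gives $\|k\beta\chi\mathbf 1_>\|_\HS^2\le C_0\int\beta\chi^2dt$.
With $\delta=\Lambda h^{1/2}$ we have
\[
\iint\beta\chi^2dt\,dw=\frac{\Lambda^2}{\delta}
\iint_{|f|<\delta|\nabla f|}\chi^2|\nabla f|\,dt\,dw\le C_0\Lambda^2\nu(O)+o(1)
\]
by Lemma \ref{layer}. Integrating \eqref{key} in $w$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{apriori}]
Choose finitely many cutoffs $\chi_i$, each supported in one of the sets $O_i$,
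such that one of them equals $1$ near each characteristic point of the
microsupport of $A$. Let $U_i,B_i$ be the operators in the corresponding models.
Take $\vartheta_1$ so that $\vartheta_1(h^2\Delta)$ is microlocally the identity
near the microsupports of $A$, $U_i$ and $B_i$. A microlocal partition of unity
and elliptic parametrices give
\[
A=\sum A_i\Op(\chi_i)U_i+hA_0\vartheta_1(h^2\Delta)P^*+\cO(h^\infty)
\]
with bounded $A_i$. Estimate $\Op(\chi_i)U_i\Pi$ by \eqref{density} and
Proposition \ref{main}, with $m_2=0$. By \eqref{moyal}, the term with $\Gamma^j$
is at most $C\Lambda^{-2}h^d\|U_i\Pi\|_\HS^2$. The lemma follows on choosing
$\Lambda$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
For admissible $\Pi$, Proposition \ref{main} and \eqref{density} give in the limit
\begin{multline}\label{limit}
(1-C_0\Lambda^{-2})\int\chi^2d\mu\le\vol(O)+C_0\Lambda^2\nu(O)\\
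+C_0\iint_{f=0}m_1^2\,dt\,dw+C_0\int m_2^2\,d\mu .
\end{multline}

(i) If $O$ does not meet $\Sigma_0$, then $\{f=0\}$ is a null set in $O$ and
$\vol(O)=\mu_+(O)$. We take $m_2=0$ and let $\chi$ and $O$ vary. This gives
\[
(1-C_0\Lambda^{-2})\mu\le\mu_++C_0\Lambda^2|\nabla f|^2\delta(f)
\]
as measures in $O_0\smallsetminus\Sigma_0$. Homogeneity was not used in the
model. We may therefore make a linear symplectic change of the variable $w$,
composing $U$ and $B$ with the corresponding metaplectic operator. This replaces
$|\nabla f|$ by $|\mathcal M\nabla f|$, with $\mathcal M$ an arbitrary symplectic
matrix, and changes nothing else in the inequality, not even $C_0$. The
symplectic group is transitive on non-zero vectors, so at each point the infimum
of $|\mathcal M\nabla f|$ over a countable dense set of $\mathcal M$ is zero.
Comparing densities with respect to $\delta(f)$, we get
$(1-C_0\Lambda^{-2})\mu\le\mu_+$. Now let $\Lambda\to\infty$.

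(ii) We may assume that $\vol(O)<\infty$. Let $O'\subset O$ be an open
neighborhood of $S$. Each point of $S$ lies on a maximal $t$ segment in
$K\cap\Sigma_0$, and this segment is contained in $S$. Arbitrarily near both of
its ends, the line contains points outside the closed set $K\cap\Sigma_0$. Hence
there is a cutoff $\chi_i=\chi_i'(t)\chi_i''(w)\in C_0^\infty(O')$, equal to $1$
near the segment, with $\partial_t\chi_i=0$ near $K\cap\Sigma_0$.

For finitely many of these, $\chi=1-\prod(1-\chi_i)$ equals $1$ on $S$. We can
write $\partial_t\chi=m_1+m_2$ with $\supp m_1\cap\Sigma_0=\emptyset$ and
$\supp m_2\cap K=\emptyset$. The last two terms of \eqref{limit} then vanish, so
\[
(1-C_0\Lambda^{-2})\mu(S)\le\vol(O)+C_0\Lambda^2\nu(O').
\]
Shrink $O'$ to $S$, recalling that $\nu(S)=0$, and then let $\Lambda\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{lower}}\label{sec:lower}

\noindent
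We shall construct an approximate solution on almost every well. Call a well
\emph{tame} if it is degenerate or if the chart is a Mizohata chart. In this
section $s=h^{99/100}$ and $J=J_\gamma(s)$.

\begin{lem}\label{tame}
For almost every $w$, every tame well $\gamma\subset O_0$ on the line $w$
satisfies
\[
\int_J\big(h^{-1/2}|\nabla f|+|\nabla^2f|+h^{1/2}\big)dt=\cO(h^{1/50}).
\]
\end{lem}
\begin{proof}
In a Mizohata chart we have $|J|=\cO(s^{1/2})$, $\nabla f=\cO(t)$ and
$\nabla^2f=0$, so the claim is clear.

If $\gamma$ is degenerate, then $|f|\le Cs^{2/3}$ on $J$. When $|J|\le s^{1/3}$
this follows since $f=\partial_tf=0$ on $\gamma$. Otherwise we apply the
inequality $\sup|\Phi'|\le C(\ell^{-1}\sup|\Phi|+\ell^2\sup|\Phi'''|)$ on
subintervals of length $\ell=s^{1/3}$.

Take $w$ so that \eqref{ae} holds for $f$ and all $f_j$. With exponent $4/5$ it
gives $\int_J|\nabla f|\,dt\le Cs^{8/15}=Ch^{0.528}$. If $|J|\le h^{1/4}$, then
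$\int_J|\nabla^2f|\,dt\le Ch^{1/4}$. If not, averaging over subintervals of length
$h^{1/4}$ gives $|\nabla f|\le Ch^{1/4}$ on $J$. Then \eqref{ae} for $f_j$ gives
$\int_J|\nabla^2f|\,dt\le Ch^{1/5}$.
\end{proof}

Fix such a well, with left end point $t_0$. Choose $\zeta\in C^\infty(\R)$ equal
to $1$ on $(-\infty,1/3]$ and to $0$ on $[2/3,\infty)$. Set
\[
e(t)=C_h\,\zeta(\Phi(t)/s)\exp\Big(-\Phi(t)/h-\int_{t_0}^tb(t',w)\,dt'\Big),
\qquad t\in J,
\]
and $e=0$ outside $J$, where $C_h>0$ is chosen so that $\|e\|=1$. Since
$0\le\Phi\le C(t-t_0)^2$ on $J$, we have $1/C\le C_h\le Ch^{-1/4}$. As $J$ shrinks
to $\gamma$, the measures $|e|^2dt$ converge weakly to $m_\gamma$.

\begin{lem}\label{quasi}
There is a function $v=e(t)\psi(t)_w$, with $\psi(t)=\varphi+\cO(h^{1/50})$ in
$\cS$ uniformly on $J$, such that $Lv=\cO(h^\infty)$. The function $U^*v$ is
microlocalized in every neighborhood of $\gamma$, and
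\[
P^*U^*v=\cO(h^\infty),\qquad UU^*v=v+\cO(h^\infty).
\]
\end{lem}
\begin{proof}
Put $\psi_0=\varphi$ and $\psi_{j+1}(t)=-\int_{t_0}^t\mathcal W\psi_j\,dt'$. By
\eqref{W} and Lemma \ref{tame}, $\psi_j=\cO(h^{j/50})$ in $\cS$, uniformly on $J$.
Let $\psi=\sum_{j\le M}\psi_j$, where $M\to\infty$ sufficiently slowly as $h\to0$.
Then
\[
(\partial_t+\mathcal W)\psi=\mathcal W\psi_M=\cO(h^\infty).
\]
Also $(\partial_t+f/h+b)e=\cO(h^\infty)$, because $\Phi\ge s/3$ where $\zeta$ is
differentiated. Hence $Lv=\cO(h^\infty)$ by \eqref{conj}. By construction $v$ is
localized near $\gamma$ in $(t,w)$, and it is localized near $\tau=0$ since $hL$
is elliptic for $\tau\ne0$. The remaining claims follow from \eqref{model} and
the properties of $U$ and $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lower}]
Let $w$ be as in Lemma \ref{tame}, and let $\gamma_1,\dots,\gamma_l\subset O$ be
distinct tame wells on that line. Let $e_i$ and $v_i$ be the corresponding
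functions. The $U^*v_i$ are asymptotically orthonormal, and by hypothesis
\[
\Gamma_wU^*v_i=T_wv_i+o(1)=e_i+o(1).
\]
Hence, for real $\chi\in C_0^\infty(O_0)$,
\[
\liminf_{h\to0}\|\chi\Gamma_w\|_\HS^2\ge\sum_i\int\chi^2dm_{\gamma_i}.
\]
We integrate in $w$, using Fatou's lemma and \eqref{density}. In Mizohata charts
this gives $\mu\ge\mu_+$ on $\Sigma_+\cap\Omega$. In an arbitrary chart, the choice
$\chi=1$ on $O$ then shows that $\vol(O)<\infty$. The inequality for general
$\chi$ shows that $\mu$ majorizes the part of $\mu_O$ which comes from degenerate
wells. That part is carried by the complement of $\Sigma_+$, and the rest of
$\mu_O$ is the restriction of $\mu_+$ to $O$. Thus $\mu\ge\mu_O$.
\end{proof}

Note that the hypothesis on $\Pi$ was only used for the functions $U^*v$ given by
Lemma \ref{quasi}, on almost every tame well.

\section{Proof of Theorem \ref{incl}}\label{sec:incl}

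\noindent
For a function $g(t,w)$ and a well $\gamma$ on the line $w$, write
$|g|_s=\max_{J_\gamma(s)}|g(\cdot,w)|$. By a diagonal argument, condition
\eqref{crit} for all $j$ and $M$ can be restated as follows. Every sequence
$s\to0$ has a subsequence along which
\begin{equation}\label{crit2}
|r_j|_s=\cO(s^\infty)\quad\text{for all $j$ and almost every well}.
\end{equation}

On the simple wells, which locally form a graph $t=t(w)$, this means that
$(\partial_t^lr_j)(t(w),w)=0$ for all $j$ and $l$. The derivatives of a smooth
function vanish almost everywhere on its zero set. So an equivalent condition is
that all $r_j$ are flat in all variables at almost every simple well. By the
uniqueness of formal division, this says that the full symbol of $Q^*$ is
formally a left multiple of that of $P^*$ at the point. This property is
invariant under conjugation by Fourier integral operators
\cite[Lemma A.1]{W}. We may therefore use Mizohata charts for the simple wells,
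and need only consider tame wells.

\begin{lem}\label{deriv}
Let $g\in C_0^\infty(\R^{1+2d})$. For almost every $w$, every tame well on the
line $w$, and all multi-indices $\alpha$ and all $M$,
\[
|\partial_w^\alpha g|_s\le Cs^{-2|\alpha|/5}|g|_s+Cs^M\quad\text{for small }s.
\]
\end{lem}
\begin{proof}
By iteration it suffices to treat $|\alpha|=1$, and we may take $g$ real. In a
Mizohata chart, for almost every $w$, the order of vanishing of $\nabla g$ at
$t=0$ is at least that of $g$. This gives the claim there.

For a degenerate well, $J=J_\gamma(s)$ has length at least $s^{1/3}/C$. Let
$\delta=1/30$. Approximating $\nabla g$ by Taylor polynomials of degree at least
$M/\delta$ on subintervals of length $s^\delta|J|$, we get
\[
|\nabla g|_s\le Cs^{-\delta}|J|^{-1}\int_J|\nabla g|\,dt+Cs^M .
\]
Apply \eqref{ae} with $\rho=|g|_s+s^{M+1}$ and exponent $1-\delta/(M+1)$. It
bounds the integral by $Cs^{-\delta}\rho$. Since $1/3+2\delta=2/5$, the lemma
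follows.
\end{proof}

\begin{proof}[Proof of the sufficiency]
Fix $M$, and let $\Pi'$ be the spectral projection in $L^2(Y)$ of the form
$\q(v)+\|Q^*v\|^2$ for the interval $[0,h^{2M+2})$. Its rank is $\cO(h^{-d})$ by
Theorem \ref{weyl}. Given a sequence $h\to0$, pass to an admissible subsequence
along which \eqref{crit2} holds with $s=h^{99/100}$ in the countably many charts
needed.

By Lemma \ref{deriv}, on almost every tame well all $w$ derivatives of all $r_j$
are $\cO(h^\infty)$ on $J_\gamma(s)$. Taylor expansion at $w$ then shows that the
function $v$ of Lemma \ref{quasi} satisfies $\Op(r)v=\cO(h^\infty)$. Hence
$Q^*U^*v=\cO(h^\infty)$ by \eqref{rem}, and so $(I-\Pi')U^*v\to0$. The proof of
Theorem \ref{lower} gives
\[
\liminf(2\pi h)^d\rank\Pi'\ge V(Y).
\]

Now let $\Pi=\Pi_{\lambda,\eps}$ with $\eps=h^{1/2}$. For $v\in\ran\Pi'$ we have
$\|v-\Pi v\|\le h^{M+1/2}\|v\|$. Thus $\Pi$ is injective on $\ran\Pi'$, and
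$\|Q^*y\|\le Ch^{M+1/2}\|y\|$ for $y$ in the image $\mathcal V$. By Theorem
\ref{weyl}, $\mathcal V$ has codimension $o(\lambda^d)$ in $\ran\Pi$.

The functions $F$ with $F''=\Pi QF\in\mathcal V$ form a subspace of codimension
$o(\lambda^d)$. For these,
\[
\|F''\|^2=(F,Q^*F'')\le Ch^{M+1/2}\|F\|\,\|F''\| .
\]
Applying Lemma \ref{dual} to the restriction of $QF-F''$ to $Y$ gives the
decomposition in Definition \ref{almost} for large $\lambda$.
\end{proof}

\begin{proof}[Proof of the necessity]
i) \emph{A large common approximate kernel.} Let $\mathcal F$ be the subspace in
Definition \ref{almost}. If $v\in\ran\Pi_{\lambda,h^{M+1}}$ and $F\in\mathcal F$,
then $|(QF,v)|\le2h^M\|F\|\|v\|$. If $Q^*v\in\mathcal F$ we can take $F=Q^*v$ and
obtain $\|Q^*v\|\le2h^M\|v\|$.

Put $\Pi=\Pi_{\lambda,h}$. By Theorem \ref{weyl}, these $v$ form a subspace of
codimension $o(\lambda^d)$ in $\ran\Pi$. Letting $M\to\infty$ slowly, we get
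orthogonal projections $\Pi''\le\Pi$ with
\[
\rank(\Pi-\Pi'')=o(h^{-d}),\qquad\|P^*\Pi''\|+\|Q^*\Pi''\|=\cO(h^\infty).
\]
By \eqref{moyal}, $\int\|T_wU(\Pi-\Pi'')\|_\HS^2dw\to0$. Given a sequence $s\to0$,
we pass to a subsequence so that $\|T_wU(\Pi-\Pi'')\|\to0$ for almost every $w$
when $h=ls$, for each $l=1,2,\dots$.

Fix such a $w$, with $n_O(w)<\infty$, for which Lemmas \ref{tame} and \ref{deriv}
hold, the latter for all $r_j$. Let $\gamma\subset O$ be a tame well on the line,
and take $e$ and $v$ from Lemma \ref{quasi}. Since $v=T_w^*e+o(1)$ and
$(I-\Pi)U^*v\to0$, the function $u=U\Pi''U^*v$ satisfies
\begin{equation}\label{u}
u=e\varphi_w+o(1),\qquad\Op(\theta)Lu=\cO(h^\infty),\qquad
\Op(\theta)\Op(r)u=\cO(h^\infty)
\end{equation}
in $L^2$, where $\theta=1$ near $\gamma$.

ii) \emph{Pointwise asymptotics.} We claim that for each $\psi\in\cS$,
\begin{equation}\label{point}
(u(t'),\psi_w)=e(t')\big((\varphi,\psi)+o(1)\big)
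\quad\text{uniformly for }t'\in J_\gamma(h).
\end{equation}
As in Lemma \ref{quasi}, we can solve
$\partial_t\psi(t)=\mathcal W^*\psi(t)+\cO(h^\infty)$ on $J_\gamma(h^{99/100})$
with $\psi(t')=\psi$ and $\psi(t)=\psi+o(1)$ in $\cS$. By \eqref{conj} and
\eqref{u}, the function $y(t)=(u(t),\psi(t)_w)$ satisfies
\[
y'+(f/h+b)y=\cO(h^\infty),\qquad y=(\varphi,\psi)e+o(1)
\]
in $L^2$ of this interval.

On $J'=J_\gamma(h\log(1/h))$ the function $e$ solves the homogeneous equation, and
the ratio of any two of its values is $\cO(1/h)$. Hence
$y=(y(t')/e(t'))e+\cO(h^\infty)$ on $J'$. Since $n_O(w)<\infty$, $\Phi$ is
monotone on each side of $\gamma$, near $\gamma$. Therefore $e=\cO(h^{3/4})$
outside $J'$, and $\|e\|_{L^2(J')}\to1$. Comparing the two expressions for $y$
proves \eqref{point}.

iii) \emph{Conclusion.} Near $\gamma$ the function $(\Op(r)u(t),\varphi_w)$ is
$\cO(h^\infty)$ in $L^2$, and its derivative is $\cO(1/h)$ in $L^2$. It is
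therefore $\cO(h^\infty)$ uniformly. Likewise $\sup_t\|u(t)\|=\cO(1/h)$. Expand
$r$ at $w$ by Taylor's formula, apply \eqref{point} to each term, and divide by
$e$, which is bounded below on $J_\gamma(h)$. For every $M$ this gives
\[
|r|\le C\sum_{0<|\alpha|<2M+2}h^{|\alpha|/2}|\partial_w^\alpha r|+Ch^M
\quad\text{on }J_\gamma(h).
\]
Put $\mathcal A=\max_{j<M}s^j|r_j|_s$. Since $J_\gamma(s)\subset J_\gamma(ls)$,
Lemma \ref{deriv} yields
\[
\Big|\sum_{j<M}l^js^jr_j\Big|_s\le Cs^{1/10}\mathcal A+Cs^M,\qquad l=1,\dots,M .
\]
The Vandermonde matrix $(l^j)$ is invertible, so
$\mathcal A\le Cs^{1/10}\mathcal A+Cs^M$. Hence $\mathcal A=\cO(s^M)$. As $M$ is
arbitrary, this proves \eqref{crit2}.
\end{proof}

\appendix
\section{}

\noindent
We prove the two estimates for smooth functions that were used above. The first
is a variant of a lemma of Colombini, Jannelli and Spagnolo \cite{CJS}.

\begin{lem}\label{small}
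Let $g\in C_0^\infty(\R^{1+2d})$ be real. For every $\delta>0$ we have
\[
\iint_{|g|\le\rho}|\nabla g|\,dt\,dw\le C_\delta\rho^{1-\delta},\qquad0<\rho\le1 .
\]
For almost every $w$ we also have, for every $0<\delta<1$,
\begin{equation}\label{ae}
\int_{|g(t,w)|\le\rho}|\nabla g(t,w)|\,dt\le C_{\delta,w}\,\rho^{1-\delta},
\qquad\rho>0 .
\end{equation}
\end{lem}
\begin{proof}
Take an integer $l>1/\delta$. On each line parallel to the $w_j$ axis, cover the
support by $\cO(\rho^{-1/l})$ intervals of length $\rho^{1/l}$. On each of them
the Taylor polynomial $\pi$ of degree $l-1$ satisfies $|g-\pi|\le C\rho$ and
$|g'-\pi'|\le C\rho^{1-1/l}$. The integral of $|\pi'|$ over
$\{|\pi|\le(C+1)\rho\}$ is at most $2l(C+1)\rho$. Each interval thus contributes
$\cO(\rho)$, and the total is $\cO(\rho^{1-1/l})$. This proves the first estimate.

It follows that $\sum_{k\ge0}2^{k(1-\delta)}\int_{|g|\le2^{-k}}|\nabla g|\,dt$ is
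an integrable function of $w$, hence finite almost everywhere. This gives
\eqref{ae}.
\end{proof}

\begin{lem}\label{layer}
Let $f\in C_0^\infty(\R^{1+2d})$ be real. Then $\nu=|\nabla f|^2\delta(f)$ is a
finite measure, and for every compact set $S$,
\[
\limsup_{\delta\to0}\frac1\delta\iint_{S\cap\{|f|<\delta|\nabla f|\}}
|\nabla f|\,dt\,dw\le C_d\,\nu(S).
\]
\end{lem}
\begin{proof}
The measure $|f_j|^2\delta(f)$ is obtained by placing the mass $|f_j|$ at each
zero of $f$ on each line parallel to the $w_j$ axis, and integrating over the
lines. Let $M\ge\sup|f_{jj}|$ be positive. By Rolle's theorem, $|f_j|$ at a zero
is at most $M$ times the distance to any other zero on the line. The total mass
on a line is therefore bounded, and $\nu$ is finite.

At each point $|\nabla f|\le\sqrt{2d}\,|f_j|$ for some $j$. After a change of
$\delta$ it thus suffices to estimate $\delta^{-1}\iint|f_j|$ over
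$S\cap\{|f|<\delta|f_j|\}$. Where $|f_j|<4M\delta$, the integrand is bounded and
tends to zero pointwise.

At any other point of this set, $f_j$ varies by at most half its value within
distance $2\delta$ on the line. So $f$ has a zero within that distance, at which
$|f_j|$ is at least half as large. These points therefore contribute at most $8$
times the $\nu$ measure of the closed $2\delta$ neighborhood of $S$, and this
measure tends to $\nu(S)$.
\end{proof}

\end{document}
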